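\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{polyrule}{Rule}[section]

\newcommand{\PED}{\textsc{Planar Edge Deletion}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Sin}{S^{\mathrm{in}}}
\newcommand{\Sout}{S^{\mathrm{out}}}

\title{A polynomial kernel for \textsc{Planar Edge Deletion}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In the \PED{} problem, also known as \textsc{Skewness}, one must
decide whether a graph can be made planar by removing at most $k$
edges. The problem is fixed-parameter tractable by a result of
Kawarabayashi and Reed (STOC~'07), and the existence of a polynomial
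kernel has remained open. We give a deterministic kernel with
$k^{O(1)}$ vertices and edges that does not increase the parameter.
The main step is an exact sparsification of graphs drawn in a disc. It
preserves the cheapest way to cut the graph, even when the pieces may
stay attached to each other through one or two vertices.
\end{abstract}

\section*{Introduction}

An \emph{edge modification problem} asks for a smallest set of changes
to the edges of a graph that brings it into a prescribed class. Most
of these problems are NP-hard, and the number $k$ of changes is their
standard parameter~\cite{CDFG23}. A \emph{polynomial kernel} is a
polynomial-time algorithm that turns an instance $(G,k)$ into an
equivalent instance $(G',k')$ of size $k^{O(1)}$ with $k'\le k$. Which
modification problems have one is a central question of the area.

For classes with infinitely many forbidden induced subgraphs, local
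rules such as the sunflower rule are not enough. Bessy and
Perez~\cite{BP13} obtained a polynomial kernel for \textsc{Proper
Interval Completion} by reducing \emph{branches}, which are parts of
the input that already belong to the class and are attached to the
rest in a simple way. Their question about \textsc{Interval
Completion} was recently answered by Sheng, Bai and Xiao~\cite{SBX26}.
Interval graphs have a linear structure. We consider planar graphs,
whose branches are two-dimensional.\\
\\
\PED{}:\\
\textbf{Input}: A graph $G$ and an integer $k$.\\
\textbf{Parameter}: $k$.\\
\textbf{Question}: Is there a set $S$ of at most $k$ edges such that
$G-S$ is planar?\\

This is the maximum planar subgraph problem, on which the
planarization method in graph drawing is based. It is
NP-complete~\cite{LG79} and fixed-parameter tractable~\cite{KR07}.
Whether it has a polynomial kernel is an open problem of the survey of
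Crespelle, Drange, Fomin and Golovach~\cite{CDFG23}. The related
\textsc{Crossing Number} problem has none unless
$NP\subseteq coNP/poly$~\cite{HD16}.

Two earlier results are closest to ours. Pilipczuk, Pilipczuk,
Sankowski and van Leeuwen~\cite{PPSL18} sparsify a plane graph while
preserving all optimal Steiner trees on its outer face. By duality,
this preserves multiway cuts. Planarization also needs
\emph{near-cuts}, because a piece that remains attached through one or
two vertices can be flipped. Jansen and W{\l}odarczyk~\cite{JW22}
preserve near-cuts up to a constant factor, and obtain a
$510$-approximate kernel for the \emph{vertex} deletion problem. In
that setting, two more deletions turn a near-cut into a cut. This
fails for edge deletion: the remaining vertices may have any degree,
so a near-cut can be arbitrarily cheaper than every cut.

\paragraph{Our results} We prove that \PED{} admits a deterministic
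polynomial kernel (Theorem~\ref{thm:main}). The core of the proof
concerns a graph $R$ drawn in a disc and attached to the rest of the
input at $b$ boundary vertices. We compute $(kb\log|V(R)|)^{O(1)}$
edges of $R$ that contain an optimal solution, whatever the rest of
the input is (Lemma~\ref{lem:flat}). To do so, we view a solution as a
network in the dual graph. We show that each node where this network
forks has three short, well-separated legs going to the boundary, and
that a planar graph has few such nodes.

Cutting a plane graph open into discs and treating long sequences of
nested cycles separately are ideas from~\cite{PPSL18,JPL19,JW22}. Our
count of nodes with three legs is in the spirit of Moore's theorem on
triods~\cite{Moo28}, and is made algorithmic by
color-coding~\cite{AYZ95}. Lemma~\ref{lem:transfer} uses van Kampen's
parity argument~\cite{vK33}, in the homological form found
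in~\cite{GPPTW17}. We borrow the word \emph{branch} from~\cite{BP13}.

\paragraph{Outline} Section~\ref{sec:prelim} gives the tools we cite,
defines branches, and proves a criterion for replacing one graph drawn
in a disc by another. Section~\ref{sec:kernel} states the reduction
rules, shows how to reduce each kind of branch, and proves that every
large instance contains a reducible one.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Planar graphs}

Input graphs are simple, auxiliary graphs may have parallel edges, and
drawings are polygonal. A \emph{$k$-deletion} of $G$ is a set $S$ of
at most $k$ edges such that $G-S$ is planar. We assume $k\ge2$, since
smaller values are handled by brute force. A quantity is
\emph{bounded} if it is at most an absolute constant. When a lemma
assumes that some quantities are bounded, the constants in its
conclusion depend only on these bounds.

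A \emph{bridge} of a cycle $C$ is a chord of $C$, or a component of
$G-V(C)$ together with its edges to $C$. Its vertices on $C$ are its
\emph{attachments}. Two bridges \emph{overlap} if they have three
common attachments, or if four distinct vertices, in their order on
$C$, are alternately attachments of one and of the other.

\begin{theorem}[Bridges~\cite{AP61}]
\label{thm:bridges}
A graph with a cycle $C$ is planar if and only if $C\cup K$ is planar
for each bridge $K$ and the bridges can be divided into two classes,
neither of which contains an overlapping pair.
\end{theorem}

In particular, if a graph is planar and at most one bridge of $C$ has
two or more attachments, then it can be drawn in a disc bounded by $C$.

\begin{theorem}[Certificates~\cite{GIS99,EGIS96}]
\label{thm:cert}
Given a planar graph $R$ and $X\subseteq V(R)$, one can compute in
polynomial time a graph $R'$ of size $O(|X|)$ with $X\subseteq V(R')$
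and the following property. For every graph $H$ that meets $R$ and
$R'$ only in $X$, the graph $R\cup H$ is planar if and only if
$R'\cup H$ is planar.
\end{theorem}

A vertex $v$ of $G$ is \emph{$\kappa$-necessary} if it belongs to every
set of at most $\kappa$ vertices whose removal makes $G$ planar. It is
\emph{$\kappa$-irrelevant} if, for every set $X\not\ni v$ of at most
$\kappa$ vertices, $G-X$ is planar whenever $G-X-v$ is. The next
statement is the first step of the algorithm of~\cite{JW22}. That step
involves no approximation.

\begin{theorem}[Treewidth reduction~\cite{JW22}]
\label{thm:tw}
There is a deterministic polynomial-time algorithm that, given a graph
$G$ and $\kappa\ge\log|V(G)|$, returns a $\kappa$-necessary vertex, a
$\kappa$-irrelevant vertex, a tree decomposition of width
$\kappa^{O(1)}$, or the correct conclusion that $G$ cannot be made
planar by removing at most $\kappa$ vertices.
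\end{theorem}

\begin{theorem}[Sparse covers~\cite{BLT14}]
\label{thm:cover}
There is a constant $\beta$ such that, given a planar graph and $r>0$,
one can compute in polynomial time a family of vertex sets of diameter
less than $r$ in which every ball of radius $r/\beta$ is contained in
some set and every vertex belongs to at most $\beta$ sets.
\end{theorem}

Assign each vertex to a set that contains its ball. This gives a
\emph{partition} into parts of diameter less than $r$, with distances
measured in the whole graph. Every ball of radius $r/\beta$ meets at
most $\beta$ parts, since the corresponding sets contain its center.

\begin{theorem}[Universal sets~\cite{NSS95}]
\label{thm:universal}
Given $n$ and $t$, one can compute in time $2^{O(t)}n^{O(1)}$ a family
of $2^{O(t)}\log n$ maps from $\{1,\dots,n\}$ to $\{0,1,2,3\}$ such
that every assignment of values to at most $t$ elements extends to a
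member of the family.
\end{theorem}

\subsection{Branches}

\begin{definition}[Branch]
A \emph{branch} of $G$ is a pair $(R,B)$, where $R$ is a planar
subgraph of $G$ and $B\subseteq V(R)$ contains every vertex of $R$
incident with an edge outside $R$. The vertices of $B$ are the
\emph{terminals}. The branch is \emph{flat} if $R$ remains planar
after the addition of a new vertex adjacent to all the terminals. A
set $Z\subseteq E(R)$ is \emph{sufficient} if, whenever $G$ has a
$k$-deletion, it has one with $S\cap E(R)\subseteq Z$.
\end{definition}

Equivalently, a branch is flat if it can be drawn in a disc with its
terminals on the boundary.

\begin{definition}[Tube]
Let $(R,B)$ be a branch drawn on the sphere, and let $O$ be a set of
at most one vertex. Let $C_1,\dots,C_m$ be cycles of $R$ that bound
nested discs, any two of which intersect exactly in $O$. Write
$R[i,j]$ for the subgraph drawn in the closed region between $C_i$ and
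$C_j$. The cycles form a \emph{tube} of length $m$ if $R[1,m]-O$
contains no terminal.
\end{definition}

\subsection{Patterns}

Fix a convex polygon $\Delta$, called the disc, and a nonempty finite
set $B\subseteq\partial\Delta$ of terminals. A \emph{disc graph} $A$
is a graph drawn in $\Delta$ that has the terminals among its vertices
and meets $\partial\Delta$ only in them. Throughout, $H$ denotes a
graph that shares only terminals with the disc graphs considered.

The \emph{faces} of $A$ are the components of $\Delta\setminus A$, and
the \emph{segments} are the components of $\partial\Delta\setminus B$.
A face is \emph{outer} if it contains a segment, and \emph{inner}
otherwise. Two faces \emph{touch} if they are equal or incident with a
common vertex. A \emph{joint} is a terminal or a vertex incident with
at least two outer faces.

A disc graph is \emph{reduced} if every nonempty set of non-terminals
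has at least three neighbors. Suppose that a connected set $U$ of
non-terminals has at most two. The subgraph induced by $U$ and its
neighbors, together with everything it encloses, meets the rest of
$A\cup\partial\Delta$ in at most two vertices. Shrink it to an edge
between them, to the single such vertex, or to nothing. The faces
outside it keep their segments and their incidences with the remaining
vertices. Repeating this gives a reduced minor $A^\circ$ of $A$, whose
faces we identify with faces of $A$.

\begin{observation}
\label{obs:reduced}
In a reduced disc graph, the angles at a non-terminal belong to
distinct faces, and two outer faces have at most two common vertices.
In particular, at most $\ell^2$ non-terminal joints have all their
outer faces in a given set of $\ell$ faces.
\end{observation}

\begin{proof}
Otherwise some closed curve in $\Delta$ meets the graph in at most two
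vertices and encloses a vertex. No enclosed vertex is a terminal.
\end{proof}

\begin{definition}[Pattern]
\label{def:pattern}
The \emph{pattern} of $A$ consists of the faces and joints of
$A^\circ$, with their incidences in $A^\circ$. It is \emph{realized} in
a disc graph $A'$ if there is a map $\varphi$, sending faces to faces
and joints to vertices or faces of $A'$, such that:
\begin{enumerate}[(i)]
\item $\varphi$ fixes the terminals, and $\varphi(f)$ contains every
  segment that $f$ contains;
\item if a joint $q$ is incident with a face $f$, then $\varphi(q)$ is
  incident with or equal to $\varphi(f)$;
\item if a face $f$ touches an outer face $a$, then $\varphi(f)$
  touches $\varphi(a)$.
\end{enumerate}
\end{definition}

We will show that the pattern captures everything that matters for
planarity. We first need a topological lemma.

\begin{lemma}
\label{lem:transfer}
Let $A'$ be a disc graph and $g:\Delta\to\Delta$ a piecewise linear
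map that is the identity on $\partial\Delta$. If $g^{-1}(A')\cup H$
embeds in the plane, then $A'\cup H$ is planar.
\end{lemma}

\begin{proof}
Triangulate the source and the target so that $g$ is simplicial and
$A'$, after subdivision, is a subcomplex~\cite[Chapter~2]{RS72}. All
counts are modulo $2$. Let $v$ be a vertex of the target, $X$ a
component of $g^{-1}(v)$, and $\sigma$ a triangle containing $v$. Let
$d(X,\sigma)$ count the triangles mapped onto $\sigma$ that have a
vertex in $X$.

Fix an edge $vw$ of the target. Count the pairs formed by an edge
mapped onto $vw$ with an end in $X$ and a triangle containing that
edge. A triangle mapped onto $vw$ contributes $0$ or $2$. An edge
contributes $2$ unless it lies on $\partial\Delta$, in which case it
is $vw$ itself. Hence $d(X,\sigma)=d(X,\sigma')$ if $vw$ lies in two
triangles $\sigma,\sigma'$. If $vw\subseteq\partial\Delta$, then
$d(X,\sigma)=1$ exactly when $v\in X$. So $d(X,\sigma)$ does not
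depend on $\sigma$, and we call $X$ \emph{odd} if it equals $1$. Over
a boundary vertex, the only odd component is the one containing it.
The number of odd components over $v$ equals the number of triangles
mapped onto any $\sigma\ni v$. It is therefore the same for all $v$,
and it is odd.

Take $H$ and the edges of the source that lie in $g^{-1}(A')$, and
contract each component $X$. The result $F$ is planar. For an edge
$e=uv$ of $A'$, fix a triangle $\sigma\supset e$, and let $\tau(e)$ be
the sum of the edges over $e$ of the triangles mapped onto $\sigma$.
The vertices of odd degree in $\tau(e)$ are the odd components over
$u$ and $v$. In particular $|\tau(e)|$ is odd. Set $\tau(e)=e$ for
$e\in E(H)$. Extended linearly, $\tau$ maps each cycle of $A'\cup H$
to a subgraph of $F$ with all degrees even.

Suppose that $A'\cup H$ contains a subdivision $K$ of $K_5$ or
$K_{3,3}$. Draw $\tau(K)$ in general position, and count the crossings
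between edges that lie over disjoint subdivided edges of $K$. Under a
deformation of the drawing, this count can change only when an edge,
lying over some subdivided edge $p$, is pulled across a vertex. The
subdivided edges disjoint from $p$ form a cycle $C_p$, and the change
is the degree of that vertex in $\tau(C_p)$, which is even. So the
count does not depend on the drawing. It is $0$ for a plane drawing.
But $K$ has a drawing with a single crossing, between edges $e,e'$ on
disjoint subdivided edges. Drawing $\tau(K)$ along it gives
$|\tau(e)|\,|\tau(e')|=1$, a contradiction.
\end{proof}

\begin{lemma}[Replacement]
\label{lem:replace}
If $A\cup H$ is planar and the pattern of $A$ is realized in $A'$, then
$A'\cup H$ is planar.
\end{lemma}

\begin{proof}
We may assume that $A=A^\circ$. The edges incident with outer faces
bound the unbounded face of $A$ in the plane. They form a graph whose
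blocks are edges and cycles, and the rest of $A$ lies inside these
cycles. Let $C$ be one of the cycles. By
Observation~\ref{obs:reduced}, a vertex of $C$ that is not a joint has
all its edges on or inside $C$. So the bridges of $C$ in $A\cup H$
that are not drawn inside $C$ attach only at joints.

We modify $A$ in three steps, for every such $C$. First, consider a
bridge inside $C$. A bounded face of this bridge is incident with at
most one of its attachments, so it contains no other bridge. We can
thus shrink the bridge to a star whose leaves are its attachments. The
remaining faces keep their incidences with $C$. Second, split each
vertex of $C$ that is not a joint into a path along $C$, with one
vertex for each star edge, in their planar order. The stars still do
not overlap each other, and their overlaps with the other bridges are
unchanged. By Theorem~\ref{thm:bridges}, the union with $H$ is still
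planar. Third, subdivide each edge of $C$, and contract the center of
each star with those of its leaves that are not joints.

Let $J$ be the resulting disc graph. Call the contracted centers
\emph{firm}, and the joints and subdivision vertices \emph{soft}. Every
vertex is of one of these kinds, and no two firm vertices are
adjacent. Each subdivision vertex lies between an outer face and an
inner face that touch in $A$. Before the contraction, $C$ and one star
form a subdivided wheel or a theta graph, whose embedding is unique up
to reflection. Hence $J\cup H$ has a plane embedding $\Sigma$ in which
the cyclic order at each firm vertex is its order in $\Delta$ or the
reverse.

Since $J\cup\partial\Delta$ is connected, the interior of each face of
$J$ is an open disc. Choose a point in each face. Join it inside the
face, by arcs that meet only at their ends, to each of its segments
and to each of its angles at soft vertices. Let $M$ be the union of
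these arcs.

\begin{claim}
\label{claim:template}
If a compact polyhedron $X\subseteq\Delta$ meets $M\cup\partial\Delta$
only in soft vertices, then $X\cup H$ embeds in the plane.
\end{claim}

\emph{Proof.} Each component of $\Delta\setminus(M\cup\partial\Delta)$
is an open disc of one of three kinds. It may contain one firm vertex
and its edges, and then its soft corners correspond to these edges in
cyclic order. It may contain one edge between two soft vertices, which
are its soft corners. Otherwise its only soft corner is a terminal.
Redraw the part of $X$ in each component in a thin neighborhood of the
corresponding star, edge or terminal of $\Sigma$.
\hfill$\diamond$\\

Let $\varphi$ be a realization. We define $g$ on
$M\cup\partial\Delta$. It is the identity on $\partial\Delta$. The
point of a face $f$ goes to a point of $\varphi(f)$. A joint $q$ goes
to $\varphi(q)$, or to a point of $\varphi(q)$ if this is a face. A
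subdivision vertex between faces $a$ and $f$ goes to a common vertex
of $\varphi(a)$ and $\varphi(f)$, or to a point of this face if they
are equal. By (i)--(iii), each arc of $M$ in a face $f$ can be mapped
to a path that stays in $\varphi(f)$, except possibly at its soft end.
Since $\Delta$ is convex, $g$ extends to a piecewise linear map
$\Delta\to\Delta$. Now apply Claim~\ref{claim:template} to
$g^{-1}(A')$, and then Lemma~\ref{lem:transfer}.
\end{proof}

\section{Kernel for \PED}
\label{sec:kernel}

The algorithm looks for a large branch that has a small sufficient
set, and replaces it by a smaller graph.

\subsection{Reduction rules}

\subsubsection{Basic rules}

A rule is \emph{safe} if it produces an equivalent instance, and
rejects only negative instances. We discard isolated vertices of $G$
whenever they appear. Let $G^\bullet$ be obtained from $G$ by
subdividing each edge once, and let
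$\kappa=k+\lceil\log|V(G^\bullet)|\rceil$.

\begin{polyrule}[Treewidth]
\label{rule:tw}
Apply Theorem~\ref{thm:tw} to $G^\bullet$ and $\kappa$. If it returns
a negative conclusion, or a necessary vertex that belongs to $G$,
reject. If it returns a necessary vertex that subdivides an edge $e$,
remove $e$ and decrease $k$ by $1$. If it returns an irrelevant vertex
$v$, remove an edge $e$ of $G$ that is subdivided by $v$ or incident
with $v$.
\end{polyrule}

\begin{polyrule}[Branches]
\label{rule:branch}
Let $(R,B)$ be a branch with a sufficient set $Z$. Apply
Theorem~\ref{thm:cert} to $R-Z$ and $X=B\cup V(Z)$. In the resulting
graph, replace each edge by $k+1$ paths of length two. Substitute this
graph for $R-Z$ if this decreases the number of edges.
\end{polyrule}

\begin{lemma}
\label{lem:safe}
Rules~\ref{rule:tw} and~\ref{rule:branch} are safe.
\end{lemma}

\begin{proof}
The $k$-deletions of $G$ correspond to the sets of at most $k$
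subdivision vertices whose removal makes $G^\bullet$ planar. This
settles Rule~\ref{rule:tw}, except in its last case. There, if $S$ is
a $k$-deletion of $G-e$, then $G^\bullet-S-v$ is planar, and hence so
is $G^\bullet-S$.

For Rule~\ref{rule:branch}, a $k$-deletion of $G$ that avoids $R-Z$ is
a $k$-deletion of the new graph. Conversely, a $k$-deletion of the new
graph leaves a path for each edge of the certificate. Its intersection
with $E(G)$ is therefore a $k$-deletion of $G$.
\end{proof}

Rule~\ref{rule:branch} applies as soon as $R$ has more than
$ck(|B|+|Z|)$ edges, for some constant $c$. It remains to find small
sufficient sets.

\subsubsection{Extracting a network from a solution}

Let $(R,B)$ be a flat branch. We assume $B\ne\emptyset$, since
otherwise the empty set is sufficient, and we view $R$ as a disc
graph. Let $\Gamma$ be the graph whose \emph{nodes} are the faces and
the vertices of $R$. Each edge of $R$ gives a \emph{dual edge} between
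the faces on its two sides, and we identify the two edges. Each vertex
is also joined to the faces incident with it. The \emph{boundary
nodes} are the terminals and the outer faces; there are at most
$2|B|$. We draw $\Gamma$ in $\Delta$ without crossings, with exactly
the boundary nodes on $\partial\Delta$.

A \emph{dual path} is a path of dual edges, possibly a single face. We
write $\dist$ for the distance between faces along dual paths. In a
subgraph of $\Gamma$, the vertices of $R$ are called \emph{gaps}, and
the components left after removing them are called \emph{walls}. A gap
and a wall are incident if an edge of the subgraph joins them.

Definition~\ref{def:pattern} applies to any subgraph of $\Gamma$ that
contains the boundary nodes, with walls in place of faces and gaps in
place of vertices. Let $\Gamma_S$ be obtained from $\Gamma$ by removing
the dual edges outside $S$. Its walls are the faces of $R-S$. So a
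pattern realized in a subgraph of $\Gamma_S$ is realized in $R-S$.

Until the end of Section~\ref{sec:tripods}, fix a graph $H$ and a
minimum set $S\subseteq E(R)$ such that $(R-S)\cup H$ is planar, and
assume $|S|\le k$. Let $\Pi$ be the pattern of $R-S$. By
Lemma~\ref{lem:replace}, $\Pi$ is not realized in $R-S'$ when
$|S'|<|S|$.

Let $N$ be a minimal subgraph of $\Gamma_S$ that contains the boundary
nodes and has a realization $\varphi$ of $\Pi$. We call $N$ the
\emph{network}. By minimality its walls are trees, and at most one
edge joins a given gap to a given wall. A \emph{fork} is a
non-boundary node of degree at least three in $N$. A \emph{fan} from a
node $v$ consists of three paths of $N$, its \emph{legs}, that are
disjoint except for their start $v$ and stop at their first boundary
node.

\begin{lemma}
\label{lem:path}
Let $N_0$ be a subgraph of $N$ that meets the rest of $N$, and the
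boundary nodes, only in $\{x,y\}$, where $x\ne y$. Let $\pi$ be an
$x$--$y$ path of $\Gamma$ with no more internal gaps than any $x$--$y$
path of $N_0$. Then $\Pi$ is still realized when $N_0$ is replaced by
$\pi$.
\end{lemma}

\begin{proof}
Let $q_1,\dots,q_g$ be the internal gaps of $\pi$ and
$\pi_0,\dots,\pi_g$ its walls, in order from $x$. For a node
$u\ne x,y$ of $N_0$, let $d(u)$ be the least number of gaps other than
$x$ on a path from $x$ to $u$ in $N_0-y$, or $\infty$ if there is no
such path. Send a face $u$ into $\pi_{\min(d(u),g)}$. Send a gap $u$
to $q_{d(u)}$ if $d(u)\le g$, and into $\pi_g$ otherwise.

Adjacent faces have the same value of $d$. A face adjacent to a gap
$u$ has value $d(u)-1$ or $d(u)$. A neighbor of $y$ has value at least
$g$. So this map, extended by the identity, sends walls into walls and
sends incident pairs to incident or equal pairs. Compose it with
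$\varphi$.
\end{proof}

\begin{lemma}
\label{lem:fan}
Every nonempty set of non-boundary nodes has at least two neighbors in
$N$. Every fork has a fan.
\end{lemma}

\begin{proof}
Suppose that such a set $U$ has at most one neighbor. If there is
none, map $U$ into any outer face. If the neighbor $x$ is a face, map
$U$ into $x$. If $x$ is a gap with a neighbor outside $U$, map $U$
into that neighbor. In the remaining case $x$ is not incident with an
outer wall, so it is not a terminal, and we map $U\cup\{x\}$ into any
outer face. In each case $\Pi$ is realized in a proper subgraph of
$N$, a contradiction.

If a fork $v$ has no fan, then by Menger's theorem it lies in a
connected set $U$ of non-boundary nodes with exactly two neighbors
$x,y$. By Lemma~\ref{lem:path}, we may keep only an $x$--$y$ path
through $U$ with fewest gaps. This removes an edge at $v$, again a
contradiction.
\end{proof}

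Let $M$ be the incidence graph of the walls and gaps of $N$. Call the
terminals and the outer walls \emph{anchors}. Given
$K\subseteq V(M)$, a gap is \emph{trapped} if $M-K$ has no path of
length at most three from it to an anchor. A gap that is not trapped
is joined in $N$ to a boundary node by a path that has at most two
gaps and avoids the walls and gaps of $K$.

\begin{lemma}
\label{lem:trapped}
If $|K|$ is bounded, then the number of trapped gaps is bounded.
\end{lemma}

\begin{proof}
Since $N\subseteq\Gamma_S$, distinct outer faces of $\Pi$ are mapped to
distinct outer walls. Hence joints are mapped to gaps. Let $K_1$
consist of $K$ and the images of the non-terminal joints whose outer
faces are all mapped into $K$. Its size is bounded by
Observation~\ref{obs:reduced}.

Call a wall $W\notin K$ \emph{blocked} if $M-K$ has no path of length
at most two from $W$ to an anchor. Such a wall is not outer. Each gap
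incident with it is in $K$, or is a non-terminal whose outer walls are
all in $K$. In particular, each image of a joint incident with $W$ is
in $K_1$. Suppose that two blocked walls are incident with the same
gaps of $K_1$ and touch the same walls of $K$. Then the faces mapped
to the first can be mapped to the second, and the first can be removed
from $N$. So the number of blocked walls is bounded.

A trapped gap outside $K_1$ is not the image of a joint, and each of
its walls is in $K$ or blocked. It serves only for condition (iii), so
by minimality no two such gaps have the same set of walls.
\end{proof}

Let $Y$ be a subgraph of $N$. An \emph{exit} from a face $x$ of $Y$ is
a path of $N$ from $x$ to another node on the boundary that has at
most two gaps and meets $Y$ only in $x$. We stop an exit at the first
boundary node after $x$.

\begin{lemma}
\label{lem:exits}
\begin{enumerate}[(i)]
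\item Every fork has a fan with a bounded number of gaps.
\item Let $Y\subseteq N$ be a union of a bounded number of paths, with
  a bounded number of gaps. Among the faces of $Y$ incident with an
  edge of $N$ outside $Y$, all but a bounded number have an exit.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a fan from $v$ with fewest gaps. On each leg, take the final
part that starts at its third gap from the end, or the whole leg if it
has fewer than three gaps. Let $K$ consist of the walls and gaps that
meet these parts or $v$. If a gap of the fan is not trapped, take a
path from it to the boundary that has at most two gaps and avoids $K$.
Reroute the last leg that this path meets along the rest of the path.
This removes at least three gaps and adds at most two. So all gaps of
the fan are trapped, and Lemma~\ref{lem:trapped} applies.

(ii) Let $K$ consist of the walls and gaps that meet $Y$. Let $W$ be a
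wall of $K$. It is a tree, and $Y\cap W$ has a bounded number of
components. So only a bounded number of faces are ends of a path of
$W$ that joins two of these components and is internally disjoint from
$Y$. From any other face $x$ of $Y\cap W$ as in the statement, follow
an edge outside $Y$ and continue without backtracking. By
Lemma~\ref{lem:fan}, we reach a boundary face or a gap, and we meet no
face of $Y$ on the way. The walks from distinct faces are disjoint in
$W$, so they reach distinct gaps. Each walk that does not reach a
trapped gap extends to an exit.
\end{proof}

\subsubsection{Three separated legs at every fork}
\label{sec:tripods}

Given a nonempty set $P$ of faces, put
$\rho(x)=\min(k+1,\,1+\dist(x,P))$. Give a dual edge $xy$ the
\emph{weight} $1/\min(\rho(x),\rho(y))$, and give all other edges of
$\Gamma$ weight $1$. The next lemma finds legs of small weight. Its
proof shows that the part of $S$ near a node must grow or shrink away
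from a few critical sizes at an exponential rate.

\begin{lemma}
\label{lem:growth}
Let $P$ have bounded size. Let $Y\subseteq\Gamma_S$ be a union of a
bounded number of paths, with a bounded number of gaps. Suppose that a
node $x_0$ is joined to a boundary node by a path of $\Gamma_S-V(Y)$
with a bounded number of gaps. Then $\Gamma-V(Y)$ has a path of weight
$O(\log k)$ from $x_0$ to a boundary node.
\end{lemma}

\begin{proof}
Let $h(z)$ be the least weight of a path from $x_0$ to $z$ in
$\Gamma-V(Y)$, with $h(z)=\infty$ if there is none or if $z\in Y$. Let
$h^*$ be the minimum of $h$ on the boundary nodes. Let $S_t$ be the set
of edges of $S$ that have, as dual edges, an end with $h\le t$. The
\emph{labels} are the faces of $P$ and one face from each wall of $Y$.
Let $\ell$ be their number, let $c=4\ell^2+11$, and let $E_Y$ be the
set of dual edges of $Y$.

Fix $t$ with $0\le t\le h^*-c$, and put $D=S_{t+c}\setminus S_t$. Each
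component of the dual subgraph formed by $D$ that has weight at least
$1$ contains a face $x$ with $\rho(x)$ at most its number of edges.
Join $x$ to $P$ by a shortest dual path. Let $F$ be the union of these
paths, so that $|F|\le|D|$. Define
\[
S^+=S\cup F,\qquad \Sin=S_{t+c}\cup F\cup E_Y,\qquad
\Sout=(S\setminus S_t)\cup F .
\]
Both $\Sin$ and $\Sout$ contain $D\cup F\cup E_Y$, and their union is
$S^+$. A face is \emph{tied} if a dual path in $D\cup F\cup E_Y$ joins
it to a label. The faces of $Y$ and the ends of edges of $F$ are tied.
A \emph{cell} is a component of the dual subgraph formed by $S^+$ on
the untied faces.

\begin{claim}
\label{claim:cell}
If a cell has a face with $h\le s$, where $t\le s\le t+c-2$, then all
its faces have $h<s+2$. The edges of $S^+$ incident with a cell all
lie in $\Sin$ if the cell has a face with $h\le t+c-2$. They all lie
in $\Sout$ if it has a face with $h\ge t+3$.
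\end{claim}

\emph{Proof.} A cell avoids $Y$, so along each of its edges $h$ changes
by at most the weight of the edge, which is at most $1$. A path in the
cell from $h\le s$ to $h\ge s+2$ would contain a subpath in $D$ of
weight at least $1$, whose faces are tied. The other two statements
follow with $s=t+c-2$ and $s=t+1$.
\hfill$\diamond$\\

We call the faces of $R-S^+$ \emph{regions}. A region is \emph{marked}
if it contains a label. An unmarked region is a cell. By
Claim~\ref{claim:cell}, an outer region that contains a face of $Y$ or
a face with $h\le t+c-2$ is marked. So, by
Observation~\ref{obs:reduced}, the pattern $\Pi^+$ of $R-S^+$ has at
most $\ell^2$ joints with $h\le t+c-3$. Choose $\theta$ with
$t+4\le\theta\le t+c-7$ such that no joint has
$\theta<h\le\theta+4$.

A joint is \emph{low} if $h\le\theta$. An unmarked region is
\emph{low} if it has a face with $h\le\theta+1$, and \emph{high}
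otherwise. By Claim~\ref{claim:cell}, a low region is a face of
$R-\Sin$ in which $h<\theta+3$, and a high region is a face of
$R-\Sout$.

We now summarize $R-\Sin$ by a graph $\mathcal T$ of bounded size. Let
$Q$ consist of the low joints and the gaps of $Y$. The \emph{trace} of
a face of $R-\Sin$ records the vertices of $Q$ incident with it and
the labelled faces that it touches. The nodes of $\mathcal T$ are the
vertices of $Q$, the labelled faces, one face for each trace that
occurs, and one common vertex for each pair of these faces that has
one. Its edges are the incidences. We regard $\mathcal T$ as an
abstract graph, in which we remember which nodes are faces, the
labels, and the names of the gaps of $Y$. As $t$ varies, there is a
bounded number of possibilities for $\mathcal T$.

Say that $J\subseteq E(R)$ \emph{fits} $\mathcal T$ if some map $\psi$
from $\mathcal T$ to $R-(J\cup E_Y)$ sends faces to faces and vertices
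to vertices, preserves incidences and labels, and fixes the gaps of
$Y$. Let $\mu(\mathcal T)$ be the least size of such a set. The set
$S_{t+c}\cup F$ fits, so $\mu(\mathcal T)\le|S_t|+2|D|$.

\begin{claim}
\label{claim:type}
If $J$ fits $\mathcal T$, then $\Pi^+$ is realized in $R-S'$, where
$S'=\Sout\cup J$.
\end{claim}

\emph{Proof.} We view $\psi$ as a map into $R-S'$. Two labels joined by
a dual path in $\Sin$ or in $\Sout$ lie in the same face of $R-S'$.
Cut a dual path of $S^+$ between two labels at its tied faces. By
Claim~\ref{claim:cell}, each piece lies in $\Sin$ or in $\Sout$. Hence
all labels of a marked region $f$ lie in one face $\varphi^+(f)$ of
$R-S'$.

Map a high region to the face that contains it. Map a low region to
the image under $\psi$ of the face of $\mathcal T$ with the same
trace. Map the low joints by $\psi$, and fix the other joints. For a
face $x$ of $R$ in a region $f$, Claim~\ref{claim:cell} gives:
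\begin{enumerate}[(a)]
\item if $f$ is not low and $h(x)\ge t+3$ (for instance if $x\in Y$),
  then $x\subseteq\varphi^+(f)$;
\item if $f$ is marked, and $x\in Y$ or $h(x)\le t+c-2$, then $x$ lies
  in a labelled face of $R-\Sin$ that $\psi$ maps to $\varphi^+(f)$.
\end{enumerate}
Condition (i) of Definition~\ref{def:pattern} follows from (a). For
(ii) and (iii), consider a vertex $u$ that is a joint or is shared by
an outer region and another region.

Suppose first that $u\in Q$, and let $u$ be incident with a face $x$
in a region $f$. If $f$ is low or (b) applies, then $\varphi^+(f)$ is
incident with $\psi(u)$ by the construction of $\mathcal T$. Otherwise
$x\notin Y$ and $h(x)>\theta+1$, so $u$ is a gap of $Y$, and (a) gives
the same conclusion. Suppose next that $u\notin Q$ and
$h(u)>\theta+4$. All faces at $u$ have $h>\theta+3$, so (a) shows that
the images of their regions are incident with $u$. These two cases
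cover all joints.

Finally, let $u\notin Q$ and $h(u)\le\theta+4$. Let $x,y$ be faces at
$u$, lying in an outer region $a$ and a region $f$. Each of $x,y$ is
in $Y$ or has $h\le t+c-2$, so $a$ is marked. If $f$ is marked or low,
then $\varphi^+(a)$ and $\varphi^+(f)$ touch by (b) and the
construction of $\mathcal T$. If $f$ is high, then $y\notin Y$ and
$h(y)>\theta+1$. So $h(x)>\theta-1\ge t+3$, and (a) applies to both
$x$ and $y$.
\hfill$\diamond$\\

The graph $(R-S^+)\cup H$ is planar. So Lemma~\ref{lem:replace} and
the minimality of $S$ give
$|S|\le|S|-|S_t|+|F|+\mu(\mathcal T)$. Together with the upper bound
on $\mu(\mathcal T)$, this yields
\[
\bigl||S_t|-\mu(\mathcal T)\bigr|\le2\,(|S_{t+c}|-|S_t|).
\]
Let $a_i=|S_{ic}|\le k$, and consider the indices $i$ with
$(i+1)c\le h^*$. The path in the statement has a node with
$ic+1<h\le ic+2$. If one of its two edges on the path is dual, then
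$a_{i+1}>a_i$. So $a_{i+1}=a_i$ holds for a bounded number of indices.

Among the other indices, fix $\mathcal T$. At most one has
$a_i=\mu(\mathcal T)$. For each $j\ge0$, at most four have
$2^j\le|a_i-\mu(\mathcal T)|<2^{j+1}$, since each of them has
$a_{i+1}-a_i\ge2^{j-1}$. Only $O(\log k)$ values of $j$ occur. Hence
$h^*=O(\log k)$.
\end{proof}

\begin{lemma}
\label{lem:tripod}
For every fork $v$ there are a nonempty set $P$ of faces, of bounded
size, and three disjoint walks $L_1,L_2,L_3$ in $\Gamma-v$ such that:
\begin{enumerate}[(i)]
\item each $L_i$ goes from a neighbor of $v$ to a boundary node and
  has weight $O(\log k)$;
\item if $x$ is a face of $L_i$, and $y$ is a face that lies on
  another walk or equals $v$, then $\dist(x,P)\le4\,\dist(x,y)$.
\end{enumerate}
Moreover, $v\in P$ if $v$ is a face.
\end{lemma}

\begin{proof}
Start from a fan with a bounded number of gaps. We will enlarge it to
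a tree $Y_0\subseteq N$ by adding a bounded number of exits, each
taken with respect to the current tree. Each leg has a \emph{tail},
which is initially the whole leg minus $v$. On each leg, we try the
following step three times.

Let $x_1$ be the first non-boundary face of the tail that has an exit,
and add this exit to $Y_0$. Let $x_2$ be the next such face, and add
its exit too. Three arms now go from $x_2$ to the boundary: one back
to $x_1$ and along its exit, the exit of $x_2$, and the rest of the
tail. They cut the disc into three regions. The node $v$ lies in one
of the two regions that border the first arm. The two arms that bound
this region form a path, which we call a \emph{shield}. The shield
separates $v$ from the third arm minus $x_2$. Redirect the leg along
this third arm, which becomes the new tail once $x_2$ is removed.

If $x_1$ or $x_2$ does not exist at some point, we stop, and the
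\emph{head} of the leg is the whole leg minus $v$. Otherwise the leg
has three shields, and its head is the part between $v$ and its final
tail. All shields are pairwise disjoint and have a bounded number of
gaps. By Lemma~\ref{lem:exits}, each head has a bounded number of gaps
and forks. So its faces can be divided into a bounded number of
\emph{free} paths, meaning dual paths whose internal nodes are
non-boundary nodes of degree two in $N$.

We put the following faces in $P$: one arbitrary face, and $v$ if it
is a face. For each ordered pair $(E,E')$ of free paths in different
heads, we add a face of $E$ nearest to $E'$. For each triple of walls,
one from each of the three shields of a leg, we fix a shortest dual
path meeting all three and add one of its faces.

\begin{claim}
\label{claim:free}
Free paths are shortest dual paths. If $x,y$ are faces of different
heads, then $\dist(x,P)\le2\,\dist(x,y)$.
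\end{claim}

\emph{Proof.} We may remove a subpath of a free path from $S$,
provided that its ends are joined by another dual path in the new set.
Indeed, $\Pi$ remains realized. The first statement follows from the
minimality of $S$. For the second, let $x\in E$, $y\in E'$ and
$r=\dist(x,y)$, and let $p\in E$ be the face chosen for $(E,E')$. Join
both $x$ and $p$ to $E'$, using at most $2r$ edges, and remove the
subpath of $E$ between $x$ and $p$. By minimality this subpath has at
most $2r$ edges.
\hfill$\diamond$

\begin{claim}
\label{claim:theta}
If a dual path $\pi$ of length $r$ meets the three shields of a leg,
then all its faces are within distance $4r$ of $P$.
\end{claim}

\emph{Proof.} Choose a wall of each shield that meets $\pi$. Let
$\pi_0$ be the path fixed for this triple, which has length at most
$r$ and meets $P$. We are done if $\pi$ meets $\pi_0$. Otherwise the
three walls contain three disjoint paths from $\pi$ to $\pi_0$. With
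subpaths of $\pi$ and $\pi_0$ they form a theta graph. So one of them,
say $E$, has all its edges strictly inside a dual cycle $\gamma$ of
this theta graph.

Add the edges of $\pi$ and $\pi_0$ to $S$. All edges of $R$ that cross
$\gamma$ are now deleted, and $\gamma$ encloses no terminal. So the
part of $R$ inside $\gamma$ is planar and disconnected from the rest,
and we may restore the edges of $E$. By minimality $|E|\le2r$, and the
claim follows.
\hfill$\diamond$\\

Let $Y$ be the union of all shields. Replace the final tail of each
leg that has three shields by the path given by
Lemma~\ref{lem:growth}, starting at the same node and avoiding $Y$.
Let $L_1,L_2,L_3$ be the resulting legs, minus $v$. Each new tail is
separated from $v$ by each of its three shields. The other two legs
are connected to $v$ and avoid these shields, so they lie on the side
of $v$. Hence the three walks are disjoint and avoid $v$. Property
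(ii) is clear if $y=v$. It follows from Claim~\ref{claim:free} if $x$
and $y$ are both in heads, and from Claim~\ref{claim:theta} otherwise.

It remains to bound the weight of the heads. A free path is a shortest
dual path with at most $k$ edges. For each face $p$ and each $r$, at
most $2r+2$ of its edges have an end within distance $r$ of $p$. So
its weight is $O(|P|\log k)$, which gives (i).
\end{proof}

\subsubsection{Reducing the flat branches}

We now show that the forks of all networks lie in one small set. Let
$n=|V(R)|+2$.

\begin{lemma}
\label{lem:forks}
Given $R$, $B$ and $k$, one can compute in polynomial time a set $Z_1$
of $k^{O(1)}|B|^3\log n$ nodes of $\Gamma$ that contains the boundary
nodes and, for every choice of $H$, $S$ and $N$ as above, all the
forks of $N$.
\end{lemma}

\begin{proof}
For each integer $s$ with $0\le s\le\log k$, use
Theorem~\ref{thm:cover} to partition the faces into \emph{parts of
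scale $s$}. They have diameter less than $2^s$ in the dual graph, and
each ball of radius $2^s/\beta$ meets at most $\beta$ of them. An
\emph{item} is a vertex of $R$ or a part of some scale.

An assignment of values in $\{0,1,2,3\}$ to the items defines a
coloring of $\Gamma$. A vertex is colored by its value. A face is
colored by the nonzero value of the part of largest scale that
contains it and has a nonzero value, or by $0$ if there is no such
part. Select each node of color $0$ that is adjacent to three
monochromatic components, of colors $1$, $2$ and $3$, each containing
a boundary node. As $\Gamma$ has no $K_{3,3}$ minor, a given triple of
components selects at most two nodes. So one assignment selects
$O(|B|^3)$ nodes.

\begin{claim}
\label{claim:items}
For each fork $v$, one can prescribe the values of $O(\log k)$ items
so that every assignment with these values selects $v$.
\end{claim}

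\emph{Proof.} Take $P$ and $L_1,L_2,L_3$ from Lemma~\ref{lem:tripod},
and let $L$ consist of $v$ and the nodes of the three walks. Give the
$O(\log k)$ vertices on $L_i$ the value $i$, and give $v$ the value
$0$ if it is a vertex. For a face $x\in L$, let $s(x)$ be the largest
integer $s\ge0$ with $2^s\le\max(1,\rho(x)/5)$. For each $s\ge s(x)$,
consider the part of scale $s$ that contains $x$. Give it the value
$i$ if its intersection with $L$ is contained in $L_i$, and the value
$0$ if there is no such $i$.

Let $x$ be a face of $L_i$. By Lemma~\ref{lem:tripod}(ii), its
distance to the faces of $L\setminus L_i$ is at least
$\max(1,\rho(x)/5)$. So its part of scale $s(x)$ has value $i$, and
its parts of larger scale have value $i$ or $0$. Thus $x$ has color
$i$. If $v$ is a face, then $s(v)=0$ and $v$ has color $0$. Hence $v$
is selected.

We count the prescribed parts. At scale $s$, each contains a face
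$x\in L$ with $\rho(x)<10\cdot2^s$. The faces with
$\dist(x,P)\le2^s/\beta$ account for at most $\beta|P|$ parts, and so
for $O(\log k)$ parts over all scales. Every other such face has
$\rho(x)=\Theta(2^s)$. Cover the faces of $L$ by $O(\log k)$ dual
walks of weight at most $2$. Along a dual edge, $\ln\rho$ changes by at
most the weight of the edge. So on each of these walks $\rho$ varies
by a bounded factor, and the walk has $O(\rho)$ edges. Such a walk
therefore matters at a bounded number of scales, and meets a bounded
number of parts at each of them.
\hfill$\diamond$\\

Apply Theorem~\ref{thm:universal} to the items, with $t=O(\log k)$.
Let $Z_1$ consist of the boundary nodes and of all nodes selected by
some member of the family.
\end{proof}

\begin{lemma}
\label{lem:flat}
Given a flat branch $(R,B)$, one can compute in polynomial time a
sufficient set of size $k^{O(1)}|B|^6\log^2n$.
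\end{lemma}

\begin{proof}
For each pair $x,y$ of distinct nodes of $Z_1$ and each $j\le k$,
consider the $x$--$y$ paths of $\Gamma$ with at most $j$ dual edges.
If there are any, fix one with fewest gaps; it can be found by dynamic
programming. Let $Z$ be the set of dual edges of all the fixed paths.

Let $S_0$ be a $k$-deletion of $G$, and let $H$ be the part of $G-S_0$
outside $R$. Choose $S$ and $N$ for this $H$, so that
$|S|\le|S_0\cap E(R)|$. By Lemma~\ref{lem:fan}, the edges of $N$ split
into paths whose ends are distinct forks or boundary nodes, and whose
internal nodes are non-boundary nodes of degree two. All the ends are
in $Z_1$.

Replace each such path, having $j$ dual edges, by the path fixed for
its ends and $j$. The maps given by Lemma~\ref{lem:path} for the
different paths fix the ends, so they combine into one. Hence $\Pi$ is
realized in $R-S'$, where $S'\subseteq Z$ is the set of dual edges of
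the new paths, and $|S'|\le|S|$. By Lemma~\ref{lem:replace},
$(S_0\setminus E(R))\cup S'$ is a $k$-deletion of $G$.
\end{proof}

\subsubsection{Cutting the tubes}

Assume that Rule~\ref{rule:tw} does not apply, so that $G$ has a tree
decomposition of width $w=\kappa^{O(1)}$. By Lemma~\ref{lem:flat},
there is a bound $\lambda(b)$, polynomial in $b$ and $\kappa$, with the
following property. Rule~\ref{rule:branch} can be applied to a branch
with at most $b$ terminals and more than $\lambda(b)$ edges whenever
the branch is flat, or comes with a sufficient set of size at most
$(k+1)^3$.

\begin{lemma}
\label{lem:tube}
There is $m=\kappa^{O(1)}$ such that, given a tube of length $m$, one
can find in polynomial time a branch to which Rule~\ref{rule:branch}
applies.
\end{lemma}

\begin{proof}
Let $\lambda=\lambda(2w+3)$ and $m=(4k+5)(2w+8+\lambda)$. Divide the
tube into $4k+5$ \emph{bands} of $2w+8+\lambda$ consecutive cycles.
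Recall that the graphs $C_i-O$ are disjoint and connected.

Consider a band $C_i,\dots,C_j$. There are no $w+2$ disjoint paths from
$C_{i+1}$ to $C_{i+w+2}$ in $R[i+1,i+w+2]-O$. Indeed, each of them
would meet all $w+2$ cycles in this range, giving a bramble of order
$w+2$. By Menger's theorem, some set $X$ of at most $w+1$ vertices,
strictly between $C_i$ and $C_{i+w+3}$, separates these two cycles in
$R[i,i+w+3]-O$. Take $X$ inclusion-minimal. Then each vertex of $X$
has a neighbor in the component $U$ of $R[i,i+w+3]-O-X$ that contains
$C_i-O$. Define $X'$ and $U'$ symmetrically at the other end of the
band.

Let $K$ be the union of the components of $R[i,j]-O-X-X'$ that meet
the $\lambda$ middle cycles. It is disjoint from $U$ and $U'$. The
edges with an end in $K$ form a branch with terminals
$X\cup X'\cup O$ and more than $\lambda$ edges. We call it the
\emph{core} of the band. If some core is flat we are done, so assume
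that none is.

\begin{claim}
\label{claim:rigid}
If a $k$-deletion $S$ avoids $R[i,j]$, then $G-S-O$ has no path from
$C_i$ to $C_j$ that avoids the open region between them.
\end{claim}

\emph{Proof.} Such a path, together with $U$ and $U'$, would form a
connected set disjoint from the core and adjacent to all its
terminals. Contracting this set in the planar graph $G-S$ would show
that the core is flat.
\hfill$\diamond$\\

Group the first $2k+2$ bands into $k+1$ consecutive pairs, and do the
same with the last $2k+2$ bands. Let $C_i,C_{i+1}$ be the first two
cycles of a pair on the first side. Choose a cycle $C$ of $R[i,i+1]$
that goes around the tube and meets $C_i$ exactly in $O$, such that
the region between $C_i$ and $C$ is minimal. It is found by repeated
improvement of $C_{i+1}$. Define a cycle $C'$ symmetrically for each
pair on the other side, using its last two cycles.

For each of the $(k+1)^2$ choices of $C$ and $C'$, let $A$ be the
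subgraph drawn in the closed region between them. Compute a minimum
edge cut $M$ between $C-O$ and $C'-O$ in $A-O$. Let $Z$ be the union
of those cuts that have at most $k$ edges. We show that the edges of
$Z$ in the core of the central band form a sufficient set for this
core. This will prove the lemma.

Let $S$ be a $k$-deletion. On each side, $S$ avoids the closed region
spanned by some pair of bands. Take $C$, $C'$, $A$ and $M$ for these
two pairs, and let $S_0=S\cap E(A)$. Let $G_0$ be obtained from $G-S$
by removing everything strictly between $C$ and $C'$.

In $G_0$, a bridge of $C$ with an attachment outside $O$ either
contains $C_i-O$ or lies between $C_i$ and $C$. In the second case it
has only one attachment, by the minimality of $C$. So at most one
bridge of $C$ has two or more attachments, and the same holds for
$C'$. By Theorem~\ref{thm:bridges}, we may therefore attach to $C$, or
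to $C'$, any graph drawn in a disc bounded by that cycle.

\begin{enumerate}[(i)]
\item Suppose that $S_0$ separates $C-O$ from $C'-O$ in $A-O$. Then
  $|M|\le|S_0|$. The graph $A-M$ is the union of two graphs that share
  only $O$, one containing $C$ and the other $C'$. Attach them to
  $G_0$ one after the other; the first does not affect the property of
  the bridges of $C'$. So $(S\setminus S_0)\cup M$ is a $k$-deletion.
\item Otherwise $A-O-S$ has a path from $C$ to $C'$. Between these
  cycles lies a band avoided by $S$. The path joins $C$ and $C'$ to the
  two ends of this band from outside it. By Claim~\ref{claim:rigid},
  $C-O$ and $C'-O$ lie in different components of $G_0-O$. So $G_0$ is
  the union of two graphs that share only $O$ and can be drawn in
  discs bounded by $C$ and $C'$. Gluing these discs to $A$ shows that
  $S\setminus S_0$ is a $k$-deletion.
\end{enumerate}
The central core is contained in $A$, so in both cases the new
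$k$-deletion meets it only in $Z$.
\end{proof}

\subsection{Detecting the branches}

\begin{lemma}
\label{lem:detect}
There is a polynomial $p$ with the following property. If
Rule~\ref{rule:tw} does not apply and $|E(G)|>p(\kappa)$, then in
polynomial time one can correctly reject or find a branch to which
Rule~\ref{rule:branch} applies.
\end{lemma}

\begin{proof}
From the tree decomposition we obtain a rooted binary tree whose
leaves are the edges of $G$. For each node of this tree, at most $w+1$
vertices are incident both with an edge below the node and with an
edge not below it. Let $q=\lfloor|E(G)|/(2k+2)\rfloor$. Take a lowest
node with more than $q$ remaining leaves below it, and remove these
leaves; there are at most $2q$ of them. Doing this $k+1$ times gives
$k+1$ edge-disjoint subgraphs. If none is planar, reject. Otherwise we
have a branch $(R,B)$ with more than $q$ edges and at most
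$b=(k+1)(w+1)$ terminals. We may assume $B\ne\emptyset$.

Draw $R$ on the sphere. Let $\Lambda$ be the incidence graph of its
vertices and faces, fix a face $o$, and put $m'=2(b+1)m$, with $m$ as
in Lemma~\ref{lem:tube}. For each terminal $t$ and each set
$O'\not\ni t$ of at most one vertex, run a breadth-first search from
$o$ in $\Lambda-O'$. Let $K_1,K_2,\dots$ be the successive layers of
vertices of $R$.

Suppose that, for some $t$ and $O'$, the terminal $t$ is not in the
first $m'$ layers. Then for each $i\le m'$, the set $K_i\cup O'$
separates $o$ from $t$ in $\Lambda$. So $o$ and $t$ lie in different
faces of the subgraph of $R$ induced by this set, and this subgraph has
a cycle separating them. At least $(b+1)m$ of these cycles all contain
$O'$ or all avoid it. Any two share at most one vertex, so they are
nested. Divide them into $b+1$ groups of $m$ consecutive cycles. One
group is a tube, and Lemma~\ref{lem:tube} applies.

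Otherwise, take for each terminal $t$ a shortest $o$--$t$ path in
$\Lambda$. For each vertex $u\ne t$ of $R$ on it, also take a shortest
$o$--$t$ path in $\Lambda-u$. The union $F$ of these paths is a
connected plane graph. It contains $B$, has at most $b'=bm'^2$
vertices of $R$, and has at most $2b'$ faces. No vertex $u$ of $R$ is
a cut node of $F$, since every terminal other than $u$ is joined to
$o$ in $F-u$. So the boundary walk of a face of $F$ visits each vertex
of $R$ at most once. The edges of $R$ in that face therefore form a
flat branch, whose terminals are the vertices on this walk. These
branches partition $E(R)$. If $q\ge2b'\lambda(b')$, one of them has
more than $\lambda(b')$ edges. This inequality holds for a suitable
polynomial $p$.
\end{proof}

\subsection{Kernelization algorithm}

The algorithm applies Rule~\ref{rule:tw} whenever it can. Otherwise,
if $|E(G)|>p(\kappa)$, it uses Lemma~\ref{lem:detect} to reject or to
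apply Rule~\ref{rule:branch}. It stops when neither step is possible.

\begin{theorem}
\label{thm:main}
The \PED{} problem admits a deterministic kernel with $k^{O(1)}$
vertices and edges, and with parameter at most $k$.
\end{theorem}

\begin{proof}
We may assume $k<|E(G)|$. Each step is safe by Lemma~\ref{lem:safe},
takes polynomial time, decreases the number of edges, and does not
increase $k$. When the algorithm stops, $G$ has no isolated vertex and
satisfies
\[
|E(G)|\le p(\kappa)=(k+\log|E(G)|)^{O(1)}.
\]
This implies $|E(G)|=k^{O(1)}$.
\end{proof}

\section{Conclusion}

We have shown that \PED{} has a polynomial kernel. Since the parameter
does not increase, exhaustive search on the kernel decides the problem
in time $2^{O(k\log k)}+|V(G)|^{O(1)}$. The result also covers
undeletable edges and positive integer costs, because an edge of cost
$c$ can be replaced by $\min(c,k+1)$ paths of length two.

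Two questions remain. The degree of our polynomial is very large,
mainly because of the bounded quantities in Lemmas~\ref{lem:trapped}
and~\ref{lem:growth}, and we have made no attempt to estimate it. Is
there a kernel of small degree? Second, the survey~\cite{CDFG23} also
asks for a polynomial kernel for edge deletion to $H$-minor-free
graphs. Our proof relies on planarity through
Lemma~\ref{lem:replace}, and does not answer this question. Edge
deletion to graphs of a fixed genus seems the natural next case.

\end{document}
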